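\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{remark}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\x}{\mathbf x_N}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}
\title[Hydrodynamic limits of hypersingular Riesz flows]{Hydrodynamic limits of hypersingular Riesz flows: the optimal rate on the line, convergence and non-convergence in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gradient flow of $N$ particles in $\R^d$ with interaction $|x|^{-s}$, $s\ge d$, whose expected limit is a porous medium equation. For $d=1$, McSwiggen and Serfaty proved convergence from well-prepared data. We remove the assumptions on the data and find the optimal uniform rate for every $s\ge1$; its exponent changes form at $s=\sqrt2$. We then turn to $d\ge2$, where the question was open. For $s=d$ we prove convergence from well-prepared data, both towards regular solutions and for a generic initial density. For $s>d$ we show that convergence fails, even from well-prepared data, whenever the energy has a periodic ground state. This covers $d=8,24$ and, by a recent preprint on the triangular lattice, $d=2$.
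\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting of the problem}
Let $s\ge d\ge1$ and $N\ge2$. We are concerned with the system
\begin{equation}\label{ode}
\dot x_i=\frac{s}{Z_NN^{s/d}}\sum_{j\ne i}\frac{x_i-x_j}{|x_i-x_j|^{s+2}},\qquad i=1,\dots,N,
\end{equation}
started from pairwise distinct points of $\R^d$, and with its empirical measure $\mu_N(t)=\frac1N\sum_i\delta_{x_i(t)}$. The normalization is
\[
Z_N=\sum_{k=1}^{N-1}k^{-s}\ \ (d=1),\qquad Z_N=\tfrac12|B_1|\log N\ \ (s=d\ge2),\qquad Z_N=\tfrac12C_{s,d}\ \ (s>d\ge2).
\]
Here $B_1$ is the unit ball and
\begin{equation}\label{Csd}
C_{s,d}=\lim_{n\to\infty}n^{-1-s/d}\min_{x_1,\dots,x_n\in[0,1]^d}\sum_{i\ne j}|x_i-x_j|^{-s},
\end{equation}
a limit which exists in $(0,\infty)$ for $s>d$ by Hardin and Saff \cite{HS}. The candidate limit of $\mu_N$ is the solution of the porous medium equation
\begin{equation}\label{pme}
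\partial_t\rho=\frac sd\,\Delta\rho^{1+s/d}.
\end{equation}

For $s<d$ the limit is of mean-field type and is well understood \cite{Du,Se}. For $s\ge d$ the known results are one-dimensional. Oelschl\"ager \cite{Oe} treated $s\ge2$ under strong conditions on the initial gaps. McSwiggen and Serfaty \cite{MS} treated all $s\ge1$ for well-prepared data, without a rate, by the scheme of \cite{SS}. They point out that the case $d\ge2$ is open.

\subsection{Gradient flow aspect}
Write $\x=(x_1,\dots,x_N)$ and give $(\R^d)^N$ the inner product $\langle\x,\mathbf y_N\rangle=\frac1N\sum_ix_i\cdot y_i$. Then \eqref{ode} is the gradient flow of $F_N$, and \eqref{pme} is the $W_2$ gradient flow of $\F$, where
\[
F_N(\x)=\frac1{2Z_NN^{1+s/d}}\sum_{i\ne j}|x_i-x_j|^{-s},\qquad \F(\rho)=\int_{\R^d}\rho^{1+s/d}\,dx.
\]
We abbreviate $F_N(t)=F_N(\x(t))$. Differentiating and using homogeneity,
\begin{equation}\label{ident}
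\frac d{dt}F_N(t)=-\|\dot{\mathbf x}_N\|^2,\qquad \frac d{dt}\int|x|^2d\mu_N(t)=2sF_N(t).
\end{equation}
These identities exclude collisions and escape in finite time, so solutions are global.

\subsection{Statement of the main results}
Let $\mathcal P_2$ denote the probability measures with finite second moment. The hypotheses of \cite{MS} are
\begin{enumerate}[label=(H\arabic*),leftmargin=3.4em]
\item $\rho_0\in\mathcal P_2$, $\F(\rho_0)<\infty$ and $W_2(\mu_N(0),\rho_0)\to0$;
\item $F_N(0)\to\F(\rho_0)$ (well-preparedness).
\end{enumerate}
Theorem~1 of \cite{MS} states that for $d=1$ they imply, for all $T>0$,
\begin{enumerate}[label=(C\arabic*),leftmargin=3.4em]
\item $\sup_{t\in[0,T]}W_2(\mu_N(t),\rho(t))\to0$;
\item $F_N(t)\to\F(\rho(t))$ for all $t\in[0,T]$;
\item $\int_0^T\|\dot{\mathbf x}_N\|^2dt\to\int_0^T|\partial\F|^2(\rho(t))\,dt$,
\end{enumerate}
where $\rho$ solves \eqref{pme} with datum $\rho_0$ and $|\partial\F|$ is the metric slope. Our first result replaces this by a sharp estimate, valid for all data.

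\begin{theo}[Dimension one]\label{th1}
Let $d=1$, $s\ge1$, and set
\[
r_N=\frac1{\log N}\ \ (s=1),\qquad r_N=N^{1-s}\ \ (1<s\le\sqrt2),\qquad r_N=N^{-\frac s{s+2}}\ \ (s\ge\sqrt2).
\]
There are $c,C>0$ depending only on $s$ with the following properties. For every $N\ge2$, every solution of \eqref{ode}, and every solution $\rho$ of \eqref{pme} with datum $\mu_0\in\mathcal P_2$,
\begin{equation}\label{rate}
W_2(\mu_N(t),\rho(t))\le W_2(\mu_N(0),\mu_0)+C\,r_N\,t^{\frac1{s+2}}\qquad\text{for all }t\ge0.
\end{equation}
For every $N\ge2$ and $t>0$ there are data for which \eqref{rate} is false with $c$ in place of $C$.
\end{theo}

Thus $W_2(\mu_N(0),\mu_0)\to0$ alone gives (C1). By Lemma~\ref{lem:energy} it also gives convergence of the energy at every $t>0$, and of the dissipation on every $[\tau,T]$ with $\tau>0$. Adding (H2), we recover the theorem of \cite{MS}.

Next let $s=d\ge2$, so that \eqref{pme} reads $\partial_t\rho=\Delta\rho^2$. We call a bounded solution \emph{regular on $[0,T_*)$} if $\rho=\phi_+$, where $\phi$ is continuous on $[0,T_*)\times\R^d$, is $C^1$ in $t$ and $C^2$ in $x$ for $t>0$, satisfies $|\phi(0,x)|\le C(1+|x|^2)$, and
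\begin{equation}\label{reg}
2\|D^2\phi(t,x)\|_{\rm op}\le\Lambda(t),\qquad \partial_t\phi\ge2|\nabla\phi|^2+d\Lambda\phi\quad\text{on }\{\phi\le0\},
\end{equation}
for some $\Lambda\in L^1_{\rm loc}([0,T_*))$. Free boundaries are allowed; see Section~\ref{sec:regular} for examples. We let $\mathcal X=\mathcal P_2\cap L^2(\R^d)$, a complete metric space for the sum of the $W_2$ and $L^2$ distances. These are exactly the densities allowed by (H1).

\begin{theo}[The critical exponent]\label{th2}
Let $s=d\ge2$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item If $\rho$ is regular on $[0,T_*)$, then \textup{(H1)--(H2)} imply \textup{(C1)--(C3)} for all $T<T_*$.
\item There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that, for every $\rho_0\in\mathcal G$, \textup{(H1)--(H2)} imply \textup{(C1)--(C3)} for all $T>0$.
\end{enumerate}
\end{theo}

Finally let $s>d\ge2$. A \emph{periodic configuration} $\mathcal C$ is a finite union of translates of a lattice, with one point per unit volume. Its energy $e(\mathcal C)$ is the mean of $\sum_{y\in\mathcal C\setminus\{x\}}|x-y|^{-s}$ over the points $x\in\mathcal C$ in a period cell. One has $\inf e=C_{s,d}$ (Lemma~\ref{lem:inf}), and the crystallization conjecture predicts that the infimum is attained. Let $r=(x_1^2+x_2^2)^{1/2}$ and let $\rho_*$ be the probability density proportional to $r^{-d}\mathbf 1_\Omega$, where $\Omega=\{(r,x_3,\dots,x_d)\in[1,2]^{d-1}\}$.

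\begin{theo}[Above the critical exponent]\label{th3}
Let $s>d\ge2$ and let $\mathcal C$ be a periodic configuration. Along a sequence $N\to\infty$ there are data satisfying \textup{(H1)} with $\rho_0=\rho_*$ and
\[
F_N(0)\to\frac{e(\mathcal C)}{C_{s,d}}\,\F(\rho_*),
\]
for which \textup{(C1)} fails for every $T>0$ and along every subsequence.

If $\mathcal C$ minimizes $e$, these data satisfy \textup{(H1)--(H2)}, and there is no $T>0$ and no subsequence such that $\mu_N(t)\rightharpoonup\rho(t)$ narrowly for all $t\in[0,T]$.
\end{theo}

By \cite{CKMRV}, the $E_8$ and Leech lattices minimize energy among configurations of the same density, for every completely monotone function of the squared distance. In particular they minimize $e$. Hence \emph{the theorem of \cite{MS} is false in dimensions $8$ and $24$ for every $s>d$.} The same optimality is established for the triangular lattice in the preprint \cite{OA}; granting it, the theorem is false in the plane for every $s>2$. In every dimension $d\ge2$, Theorem~\ref{th3} shows unconditionally that an arbitrarily small initial excess of energy can destroy convergence, in contrast with Theorem~\ref{th1}.

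Two questions are not settled here. We do not know whether $\mathcal G$ can be taken equal to $\mathcal X$. And for $d\notin\{2,8,24\}$, our counterexample satisfies (H2) only if $e$ has a minimizer.

\subsection{Other related works}
From \cite{MS} we take the second identity in \eqref{ident}, the splitting of the one-dimensional energy by index gap, the use of cell averages of the quantile function, and the device of making a vector field monotone by adding a multiple of the identity. The qualitative removal of (H2) for $d=1$ could also be approached by combining their $\Gamma$-convergence result with the stability theory of convex gradient flows \cite{At}; this would give no rate.

Rates for a mollified one-dimensional porous medium equation are proved in \cite{CEFS,CGS}. As in \cite{CGS}, we compare two velocity fields at the same solution and use the Aronson--B\'enilan inequality. A discrete form of that inequality, for a nearest-neighbour scheme, is obtained in \cite{DM}.

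Theorem~\ref{th2} uses a modulated energy, in the tradition of \cite{Du,Se}. Such arguments have led to \eqref{pme} for other particle systems: for smooth kernels of range much larger than $N^{-1/d}$ in \cite{Oe} and recently \cite{KP}, and for a Lagrangian scheme in \cite{GMN}. Here the kernel is not integrable, and all scales between $N^{-1/d}$ and $1$ contribute. Deducing a generic statement from weak--strong stability is a known device, used for the Euler equations in \cite{Li}.

For $d=2$ the data of Theorem~\ref{th3} are approximations of the conformal crystals of \cite{RP}. Failure of convergence for other particle gradient flows was found in \cite{GMPS}, where the cause is the trapping of dipoles.

\subsection{Plan of the paper}
Section~\ref{sec:limit} recalls what we need about \eqref{pme}. Sections~\ref{sec:one}, \ref{sec:crit} and \ref{sec:super} are independent of one another and prove Theorems~\ref{th1}, \ref{th2} and \ref{th3}.

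\section{The limiting flow}\label{sec:limit}
The following facts are classical; see \cite[Ch.~8 and 11]{AGS}, \cite{Va} and, for \eqref{AB}, \cite{AB}.

\begin{prop}\label{prop:facts}
For each $\mu_0\in\mathcal P_2$, the $W_2$ gradient flow $\rho$ of $\F$ starting from $\mu_0$ exists, is unique, and is the weak solution of \eqref{pme}. Moreover:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item The flow is a contraction for $W_2$. The curve $\rho$ is $W_2$-continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$.
\item For $t>0$, $\rho$ is continuous, and smooth where it is positive. The comparison principle holds, and compactly supported data give compactly supported solutions.
\item $\F(\rho(t))$ is nonincreasing and locally absolutely continuous on $(0,\infty)$, and on $[0,\infty)$ if $\F(\mu_0)<\infty$. With $|\dot\rho|$ the metric speed,
\[
-\frac d{dt}\F(\rho)=|\dot\rho|^2=|\partial\F|^2(\rho),\qquad \frac d{dt}\int|x|^2\rho\,dx=2s\F(\rho).
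\]
\item If $d=1$, the quantile function $Q(t)\in L^2(0,1)$ of $\rho(t)$ satisfies $\partial_tQ=-(s+1)(\partial_x\rho^s)\circ Q$ for a.e.\ $t>0$, and in the sense of distributions
\begin{equation}\label{AB}
\partial_x^2\rho^s\ge-\frac1{(s+1)(s+2)t}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:energy}
Suppose $W_2(\mu_N(t),\rho(t))\to0$ for all $t\in(0,T')$. Then $F_N(t)\to\F(\rho(t))$ on $(0,T')$, and the dissipation converges on compact subintervals of $(0,T')$. If \textup{(H1)--(H2)} also hold, then \textup{(C2)--(C3)} hold for all $T<T'$.
\end{lem}
\begin{proof}
By \eqref{ident}, the second moments of $\mu_N$ are concave in $t$. They converge pointwise to that of $\rho$, which is $C^1$ on $(0,T')$. So the derivatives $2sF_N(t)$ converge to $2s\F(\rho(t))$. For both flows, the dissipation on an interval is the difference of the energies at its ends.
\end{proof}

\section{The optimal rate in dimension one}\label{sec:one}
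In this section constants depend only on $s$, and
\[
\alpha=\frac s{s+2},\qquad q=\frac1\alpha=1+\frac2s,\qquad\beta=\frac1{s+2}.
\]
We write $\mathcal M$ for the uncentered Hardy--Littlewood maximal operator. For $0<h<1$ we let $D_hY(y)=(Y(y+h)-Y(y))/h$ on $(0,1-h)$.

\subsection{Regularity in the mass variable}\label{sec:mass}
Fix a continuous, compactly supported probability density $\rho$ such that $p=\rho^s$ satisfies $p''\ge-1$. Let $R$ be its distribution function, $Q$ its quantile function, and $g=(s+1)p'$, a right-continuous $BV$ function. Define
\[
u=g\circ Q\ \text{ on }(0,1),\qquad u=0\ \text{ elsewhere},\qquad P(y)=\int_0^yu.
\]
Since $(s\rho^{s+1})'=g\rho$, we have $P(R(x))=s\rho(x)^{s+1}$. So $P$ is nonnegative and Lipschitz, and vanishes outside $(0,1)$. Since $Q'=1/\rho(Q)$ a.e., Jensen's inequality gives
\begin{equation}\label{jensen}
(D_hQ(y))^{-s}\le\frac1h\int_y^{y+h}\rho(Q)^s,\qquad\text{where}\quad\int_0^1\rho(Q)^s=\F(\rho).
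\end{equation}
Let $\omega_r(y)$ be the essential oscillation of $u$ on $(y-r,y+r)$, and let
\[
\mathcal D(y)=\int_\R\frac{|u(y)-u(z)|}{|y-z|^{1+\alpha}}\,dz.
\]

\begin{lem}\label{lem:osc}
For all $r>0$, $\|\omega_r\|_{L^q(\R)}\le Cr^\alpha$. If $s<2$, then also $\|\mathcal D\|_{L^2(0,1)}\le C$.
\end{lem}
\begin{proof}
\emph{Step 1: Counting level crossings.} Suppose $|p'(x)|>\delta$. Since $p(z)\ge p'(x)(z-x)-\frac12(z-x)^2$, we have $p>\delta^2/4$ on one of the intervals $[x+\frac\delta2,x+\delta]$, $[x-\delta,x-\frac\delta2]$. As $\int\rho=1$, this gives $\|u\|_\infty\le C$. By the weak $(1,1)$ bound for $\mathcal M$ it also gives, for every interval $I$,
\begin{equation}\label{weak}
|\{x\in I:|g|>\delta\}|\le C\delta+C|\{x\in I:p>c\delta^2\}|.
\end{equation}

For a.e.\ $\theta$ the set $\{u>\theta\}$ is essentially a finite union of intervals. Let $B_\theta\subset[0,1]$ be the set of their finite endpoints. Let $J$ be a bounded open interval and $I=R^{-1}(J)$, so that $\int_I\rho\le|J|$. Set $T(a)=\int_0^a\mathbf 1_{\{\delta<|\theta|<2\delta\}}d\theta$. The function $T\circ g$ is bounded by $\delta$, and by the chain rule in $BV$ its derivative is at least $-(s+1)\mathbf 1_{\{|g|>\delta\}}$. By the coarea formula and the monotonicity of $Q$,
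\[
\int_{\delta<|\theta|<2\delta}\#(B_\theta\cap J)\,d\theta\le\operatorname{Var}_I(T\circ g)\le2\delta+2(s+1)|\{x\in I:|g|>\delta\}|.
\]
Insert \eqref{weak}, multiply by $\delta^{q-2}$ and integrate over $0<\delta<|J|^\alpha$. Since $p^{(q-1)/2}=\rho$, we obtain
\begin{equation}\label{carleson}
\int_{|\theta|\le|J|^\alpha}|\theta|^{q-1}\#(B_\theta\cap J)\,d\theta\le C|J|+C\int_I\rho\le C|J|.
\end{equation}
As $\|u\|_\infty\le C$, one fixed large $J$ gives $\int_\R|\theta|^{q-1}\#B_\theta\,d\theta\le C$.

\step{Step 2: The oscillation.} The set $B_\theta$ meets $(y-r,y+r)$ for a.e.\ $\theta$ in an interval of length $\omega_r(y)$. Therefore
\[
\omega_r(y)^q\le C\int_\R|\theta|^{q-1}\#\big(B_\theta\cap(y-r,y+r)\big)\,d\theta.
\]
Integration in $y$ gives $\|\omega_r\|_q^q\le Cr$.

\step{Step 3: Distant pairs in $\mathcal D$.} Let $s<2$, that is, $\alpha<\frac12$. We bound $\int f\mathcal D$ for $f\ge0$ supported in $[0,1]$ with $\|f\|_2=1$. Put $m=\max(|u(y)|,|u(z)|)$. If $|y-z|\ge m^q$, then
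\[
\frac{|u(y)-u(z)|}{|y-z|^{1+\alpha}}\le k_{|u(y)|}(y-z)+k_{|u(z)|}(y-z),\qquad k_a(\xi)=\frac{a\,\mathbf 1_{\{|\xi|\ge a^q\}}}{|\xi|^{1+\alpha}}.
\]
Each $k_a$ has an even majorant, nonincreasing on $(0,\infty)$, of integral at most $C$. Also $k_0=0$. So these pairs contribute at most $C\int_0^1(f+\mathcal Mf)\le C$.

\step{Step 4: Close pairs in $\mathcal D$.} Let $|y-z|<m^q$, with $y,z$ continuity points of $u$. The levels $\theta$ between $u(y)$ and $u(z)$ with $|\theta|>m/2$ form a set of measure at least $\frac14|u(y)-u(z)|$. For a.e.\ such $\theta$, some $b\in B_\theta$ lies between $y$ and $z$, and $|y-b|\le|y-z|<\ell_\theta:=(2|\theta|)^q$. Integrating in $z$, these pairs contribute at most
\[
C\int_\R\sum_{b\in B_\theta}\int_{|y-b|<\ell_\theta}\frac{f(y)\,dy}{|y-b|^\alpha}\,d\theta\le C\int_\R\sum_{b\in B_\theta}|\theta|^{q-1}\Big(\frac1{2\ell_\theta}\int_{b-\ell_\theta}^{b+\ell_\theta}f^\kappa\Big)^{1/\kappa}d\theta.
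\]
We used H\"older's inequality with a fixed $\kappa\in(\frac1{1-\alpha},2)$. The measure $\nu=\int\sum_{b\in B_\theta}\delta_{(b,\ell_\theta)}|\theta|^{q-1}d\theta$ on the upper half-plane is supported in $[0,1]\times[0,C]$. By \eqref{carleson} it satisfies $\nu(J\times(0,|J|])\le C|J|$. For such measures, Carleson's lemma \cite[Ch.~II, \S2]{St} gives $\int G\,d\nu\le C\int_\R\sup_{|y-b|<\ell}G(b,\ell)\,dy$ for $G\ge0$. So the last display is at most $C\int_{-C}^C(\mathcal Mf^\kappa)^{1/\kappa}$, which is bounded because $\kappa<2$.
\end{proof}

\subsection{Consistency at a given index gap}
Let $\pi_h=s(D_hQ)^{-s-1}$ on $(0,1-h)$ and $\pi_h=0$ elsewhere. Set
\[
e_h(y)=\frac{\pi_h(y)-\pi_h(y-h)}h-u(y),\qquad\sigma_r(y)=\frac1r\int_{y-r}^{y+r}|u(z)-u(y)|\,dz.
\]

\begin{lem}\label{lem:cons}
For $y\in(0,1)$ we have $|e_h(y)|\le Ch\int_h^\infty\sigma_r(y)\,r^{-2}dr$.
\end{lem}
\begin{proof}
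Fix $y$ and let $\Sigma=\sup_{r\ge h}\frac hr\sigma_r$. Since $r\sigma_r$ is nondecreasing, it suffices to prove $|e_h(y)|\le C\Sigma$. For $|z-y|\le r$ we have $|P(z)-P(y)-u(y)(z-y)|\le r\sigma_r$. As $P\ge0$, this implies
\begin{equation}\label{pos}
r|u(y)|\le P(y)+r\sigma_r\qquad\text{for all }r>0.
\end{equation}
It also implies $|P-P(y)|\le\eta:=h|u(y)|+h\sigma_h$ on $[y-h,y+h]$.

\step{Case 1: $P(y)\le2\eta$.} Taking $r=4h$ in \eqref{pos} gives $|u(y)|\le C\Sigma$, hence $\eta\le Ch\Sigma$. Now $1/D_hQ(y)$ is the mean of $\rho$ on $[Q(y),Q(y+h)]$. So $\pi_h(y)$ is either $0$ or a value taken by $P$ on $[y,y+h]$, and likewise for $\pi_h(y-h)$ on $[y-h,y]$. Both lie in $[0,3\eta]$, and the claim follows.

\step{Case 2: $P(y)>2\eta$.} Then $P>0$ on $[y-h,y+h]$, so this interval lies in $(0,1)$ and $Q$ is $C^1$ on it, with $Q'=(P/s)^{-1/(s+1)}$. By Taylor's formula,
\[
\pi_h(y)=\Big(\frac1h\int_y^{y+h}P^{-\frac1{s+1}}\Big)^{-s-1}=P(y)+\frac h2u(y)+O\Big(h\sigma_h+\frac{h^2u(y)^2}{P(y)}\Big).
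\]
The same holds for $\pi_h(y-h)$, with $-\frac h2u(y)$. If $u(y)\ne0$, take $r=2P(y)/|u(y)|>h$ in \eqref{pos}. This gives $|u(y)|\le2\sigma_r$, so that $h^2u(y)^2/P(y)=2h^2|u(y)|/r\le4h\Sigma$.
\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{th1}}
\step{Step 1: Reduction.} By contraction we may assume $\mu_0=\mu_N(0)$, so $\rho(t)$ has compact support. Order the particles and let $X(t)$ be the quantile function of $\mu_N(t)$. Then $W_2(\mu_N,\rho)=\|X-Q\|$, with norms and brackets now those of $L^2(0,1)$. Write $h=k/N$ and $w_k=k^{-s}/Z_N$ for $1\le k<N$, so that $\sum_kw_k=1$. We have
\begin{equation}\label{split}
F_N=\sum_kw_k\int_0^{1-h}(D_hX)^{-s},\qquad\langle\partial_tX,Y\rangle=\sum_kw_k\int_0^{1-h}s(D_hX)^{-s-1}D_hY
\end{equation}
for all $Y\in L^2(0,1)$. Define $u$ from $\rho(t)$ as in Section~\ref{sec:mass}, so that $\partial_tQ=-u$. For a.e.\ $t$,
\[
\frac12\frac d{dt}\|X-Q\|^2=\sum_kw_kJ_k,\qquad J_k=\int_0^{1-h}s(D_hX)^{-s-1}D_h(X-Q)+\langle u,X-Q\rangle.
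\]
Since $X(0)=Q(0)$, \eqref{rate} follows by integration from
\begin{equation}\label{goal}
\sum_kw_kJ_k\le\begin{cases}Cr_Nt^{\beta-1}\|X-Q\|&\text{if }s\le2,\\ Cr_N^2t^{2\beta-1}&\text{if }s>2.\end{cases}
\end{equation}
Replacing $\rho(t,x)$ by $t^\beta\rho(t,t^\beta x)$ and $X$ by $t^{-\beta}X$ multiplies $J_k$ by $t^{1-2\beta}$. By \eqref{AB}, the new density satisfies $p''\ge-1$. It therefore suffices to prove \eqref{goal} with $t=1$, in the setting of Section~\ref{sec:mass}.

\step{Step 2: The case $s\le2$.} Since $a\mapsto a^{-s-1}$ is decreasing,
\[
J_k\le\int\pi_hD_h(X-Q)+\langle u,X-Q\rangle=-\langle e_h,X-Q\rangle.
\]
We must thus show that $\|\sum_kw_ke_{k/N}\|\le Cr_N$. Let $s<2$. We have
\[
kw_kh^\alpha\le\max(N^{-\alpha},N^{1-s})/Z_N\le Cr_N.
\]
By Lemma~\ref{lem:cons} and Fubini's theorem, pointwise on $(0,1)$,
\[
\sum_kw_k|e_{k/N}|\le Cr_N\int_0^\infty\sum_{k\le rN}\frac1k\Big(\frac kN\Big)^{1-\alpha}\sigma_r\,\frac{dr}{r^2}\le Cr_N\int_0^\infty\sigma_r\,\frac{dr}{r^{1+\alpha}}\le Cr_N\mathcal D,
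\]
and Lemma~\ref{lem:osc} concludes. If $s=2$, then $q=2$. From $\sigma_r\le2\omega_r$ a.e.\ and the two lemmas we get $\|e_h\|\le Ch^{1/2}$, and $\sum_kw_k(k/N)^{1/2}\le CN^{-1/2}$.

\step{Step 3: A lowered pressure.} For $s>2$ we use, instead of $\pi_h$, the function $\pi(y)=\tilde P(y+\frac h2)$, where $\tilde P=(P-h\omega_h)_+$. We claim that
\begin{equation}\label{lower}
\pi=0\ \text{ outside }(0,1-h),\qquad\frac1h\int_{z-h}^z\pi\le P(z)\ \text{ for all }z.
\end{equation}
If $m\le\frac h2$ or $m\ge1-\frac h2$, then $u$ vanishes on a subinterval of $(m-h,m+h)$. So $|u|\le\omega_h(m)$ a.e.\ on $(m-h,m+h)$, and $P(m)\le h\omega_h(m)$. This is the first claim. For the second, let $0\le a\le\frac h2$ and $\omega=\omega_{h/2}(z)$. Then $\omega_h(z\pm a)\ge\omega$ and $P(z+a)+P(z-a)\le2P(z)+h\omega$. For nonnegative numbers, $(A-b)_++(B-b)_+\le(A+B-b)_+$. Hence $\tilde P(z+a)+\tilde P(z-a)\le2P(z)$, and we average in $a$.

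\step{Step 4: The case $s>2$.} For $a,b>0$ and $\pi\ge0$, convexity and Young's inequality give
\[
sa^{-s-1}(a-b)\le b^{-s}-a^{-s}\le b^{-s}+\pi a-(s+1)(\pi/s)^{\frac s{s+1}}.
\]
We integrate this with $a=D_hX$ and $b=D_hQ$. By \eqref{jensen}, $\int(D_hQ)^{-s}\le\F(\rho)$. By \eqref{lower} and the ordering of the particles,
\[
\int\pi D_hX\le\sum_{i=1}^{N-1}P(i/N)(x_{i+1}-x_i)=-\langle u,X\rangle.
\]
Moreover $-\langle u,Q\rangle=-\int x(s\rho^{s+1})'dx=s\F(\rho)$, and $\F(\rho)=\int_0^1(P/s)^{s/(s+1)}$. Altogether, by Lemma~\ref{lem:osc},
\[
J_k\le(s+1)\int_0^1\Big[(P/s)^{\frac s{s+1}}-(\tilde P/s)^{\frac s{s+1}}\Big]\le C\int_0^1(h\omega_h)^{\frac s{s+1}}\le Ch^{(1+\alpha)\frac s{s+1}}=Ch^{2\alpha}.
\]
For $s>2$ we have $s-2\alpha>1$, so $\sum_kw_k(k/N)^{2\alpha}\le CN^{-2\alpha}$. This proves \eqref{goal}.\qed

\subsection{Proof of optimality}
Fix $N$ and $t$, and let $S$ be the supremum of $W_2(\mu_N(t),\rho(t))-W_2(\mu_N(0),\mu_0)$ over all data. We give two lower bounds for $S$, which together yield $S\ge cr_Nt^\beta$.

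\step{Distant particles.} Take $x_i(0)=iL$ and $\mu_0=\mu_N(0)$. For large $L$, $\rho(t)$ is a sum of $N$ Barenblatt profiles of mass $1/N$ with disjoint supports. By scaling, $W_2(\mu_N(0),\rho(t))=c(N^{-s}t)^\beta$. By \eqref{ident}, $W_2(\mu_N(t),\mu_N(0))^2\le tF_N(0)$, which tends to $0$ as $L\to\infty$. Hence $S\ge cN^{-\alpha}t^\beta$.

\step{Self-similar solutions.} Take $\mu_0=\delta_0$, and let $\kappa$ be the energy of the Barenblatt profile $\bar\rho$ with second moment $1$. By Proposition~\ref{prop:facts}(iii) and scaling, $W_2(\rho(t),\delta_0)=(s(s+2)\kappa t)^\beta$. Let $\mathbf y_N$ minimize $F_N$ on the unit sphere, with minimum $\kappa_N$. By homogeneity $-\nabla F_N(\mathbf y_N)=s\kappa_N\mathbf y_N$, so $(\tau+s(s+2)\kappa_Nt)^\beta\mathbf y_N$ solves \eqref{ode} for each $\tau>0$. Letting $\tau\to0$ gives $S\ge c(\kappa^\beta-\kappa_N^\beta)t^\beta$.

To bound $\kappa_N$, let $Q$ be the quantile function of $\bar\rho$ and $Y$ its average on the $N$ cells of length $1/N$. Then $\|Y\|\le1$, so $\kappa_N\le F_N(Y)$. By Jensen's inequality and \eqref{jensen},
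\[
\int_0^{1-h}(D_hY)^{-s}\le\int_0^{1-h}(D_hQ)^{-s}\le\int_0^1\bar\rho(Q(y))^s\min(1,y/h)\,dy.
\]
This is at most $\kappa$ for all $h$, and at most $\kappa-c$ for $h\ge\frac12$. By \eqref{split}, $\kappa-\kappa_N\ge c\sum_{k\ge N/2}w_k\ge cN^{1-s}/Z_N$. Hence $S\ge cN^{1-s}t^\beta/Z_N$.\qed

\section{The critical exponent in higher dimension}\label{sec:crit}
Let $s=d\ge2$. Data satisfying (H1)--(H2) exist for all $\rho_0\in\mathcal X$. Indeed, if $\rho_0$ is constant on finitely many cubes and zero elsewhere, one fills each cube with a cubic lattice of spacing about $(N\rho_0)^{-1/d}$; a diagonal argument gives the general case.

\subsection{A weighted lower bound}
For a vector field $\psi$, set
\[
E_N[\psi]=\frac d{2Z_NN^2}\sum_{i\ne j}\frac{(\psi(x_i)-\psi(x_j))\cdot(x_i-x_j)}{|x_i-x_j|^{d+2}}.
\]
Along \eqref{ode} this equals $\frac1N\sum_i\dot x_i\cdot\psi(x_i)$, and $E_N[\mathrm{id}]=dF_N$. The next lemma extends \cite[Prop.~3.1]{MS} to $s=d\ge2$. The new difficulty is that the weight of a pair depends on its direction. We show that, under an energy bound, the anisotropic part does not carry the factor $\log N$.

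\begin{lem}\label{lem:weight}
Let $\psi\in C^1(\R^d;\R^d)$ be monotone with bounded gradient. Let $\rho\in L^2$ be nonnegative, continuous and vanishing at infinity, and let $K>0$. As $N\to\infty$, uniformly over configurations with $F_N\le K$,
\[
E_N[\psi]\ge\int\dv\psi\,(2\rho\,d\mu_N-\rho^2dx)-o(1).
\]
\end{lem}
\begin{proof}
\emph{Step 1: Decomposition into scales.} Let $G_\tau(z)=(4\pi\tau)^{-d/2}e^{-|z|^2/4\tau}$ and $L=\frac2d\log N$. Write $\mu=\mu_N$ and $z=x-y$. From $|z|^{-d}=\frac d2|B_1|\int_0^\infty G_\tau(z)\frac{d\tau}\tau$ and its gradient,
\begin{align}
F_N&=\frac1L\int_0^\infty\iint_{x\ne y}G_\tau(z)\,d\mu\,d\mu\,\frac{d\tau}\tau,\notag\\
E_N[\psi]&=\frac1L\int_0^\infty\iint(\psi(x)-\psi(y))\cdot z\,\frac{G_\tau(z)}{2\tau}\,d\mu\,d\mu\,\frac{d\tau}\tau.\label{EG}
\end{align}
The function $n(\tau)=\|G_{\tau/2}*\mu\|_2^2=\iint G_\tau\,d\mu\,d\mu$ is nonincreasing, and the diagonal contributes $(4\pi\tau)^{-d/2}/N$ to it. Since $e^{-L}=N^{-2/d}$, we get $\int_{e^{-L}}^\infty n(\tau)\frac{d\tau}\tau\le KL+C$. With $\varepsilon=e^{-L+\sqrt L}$, it follows that
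\begin{equation}\label{neps}
n(\varepsilon)\le(KL+C)/\sqrt L=o(L).
\end{equation}
The integrand of \eqref{EG} is nonnegative, so we may keep only $\tau\in(\varepsilon,1)$.

\step{Step 2: Factoring the weight.} Let $\chi\in C_c(\R^d;[0,1])$, let $A\ge0$ be the symmetric part of $\nabla\psi$, and put $B=\chi A^{1/2}$. By monotonicity and local uniform continuity,
\[
(\psi(x)-\psi(y))\cdot z\ge\chi(x)\chi(y)(\psi(x)-\psi(y))\cdot z\ge B(x)z\cdot B(y)z-\varpi(|z|)|z|^2,
\]
with $\varpi$ bounded, nondecreasing and $\varpi(0^+)=0$. Separating the pairs with $|z|\le\eta$ from the others, the last term contributes at most $d\varpi(\eta)K+C\eta^{-d}/L$ to \eqref{EG}, for any $\eta>0$. It is therefore $o(1)$.

\step{Step 3: The main term.} Let $m=B\mu$, a matrix-valued measure, and use Hilbert--Schmidt norms. Since $\frac1{2\tau}z\otimes z\,G_\tau=G_\tau I+2\tau D^2G_\tau$,
\[
\iint B(x)z\cdot B(y)z\,\frac{G_\tau(z)}{2\tau}\,d\mu\,d\mu=\|G_{\tau/2}*m\|_2^2-\frac1{(2\pi)^d}\int2\tau e^{-\tau|\xi|^2}|\hat m(\xi)\xi|^2d\xi.
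\]
We have $\int_\varepsilon^\infty|\xi|^2e^{-\tau|\xi|^2}d\tau=e^{-\varepsilon|\xi|^2}$. So the integral of the second term against $\frac{d\tau}{L\tau}$ is at most
\[
\frac2L\|G_{\varepsilon/2}*m\|_2^2\le\frac2L\|B\|_\infty^2n(\varepsilon)=o(1),
\]
by \eqref{neps}. For the first term,
\[
\|G_{\tau/2}*m\|_2^2\ge2\int B:\big(G_{\tau/2}*(\rho B)\big)\,d\mu-\int\rho^2|B|^2dx.
\]
As $\tau\to0$, $G_{\tau/2}*(\rho B)\to\rho B$ uniformly. The measure $\frac{d\tau}{L\tau}$ on $(\varepsilon,1)$ has mass tending to $1$ and concentrates at $0$. As $|B|^2=\chi^2\dv\psi$, we obtain the lemma with $\chi^2\dv\psi$ in place of $\dv\psi$. Finally take $\chi=1$ on a large ball, and use that $\dv\psi$ is bounded and nonnegative and that $\rho$ vanishes at infinity.
\end{proof}

\subsection{Stability of regular solutions}
\begin{prop}\label{prop:stab}
Let $\rho=\phi_+$ be regular on $[0,T_*)$ with datum $\rho_0$, and let $T<T_*$. There is $C=C(\phi,T)$ such that, whenever $W_2(\mu_N(0),\nu)\to0$ and $F_N(0)\to E<\infty$,
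\[
\limsup_{N\to\infty}\sup_{t\le T}W_2(\mu_N(t),\rho(t))\le CW_2(\nu,\rho_0)+C\Big|E-2\int\phi(0)\,d\nu+\int\rho_0^2\Big|^{1/2}.
\]
\end{prop}
\begin{proof}
\emph{Step 1: The modulated energy.} Let $v=-2\nabla\phi$, $\mathbf v=(v(t,x_i(t)))_i$, and
\[
H_N(t)=F_N(t)-2\int\phi\,d\mu_N+\int\rho^2dx.
\]
With $\phi_-=\rho-\phi$, the equation on $\{\phi>0\}$ and \eqref{reg} on $\{\phi\le0\}$ give
\[
\partial_t\phi\ge\tfrac12|v|^2-\rho\dv v-d\Lambda\phi_-\qquad\text{everywhere}.
\]
Since $\nabla\rho^2=-\rho v$, we also have $\frac d{dt}\int\rho^2=-\int\rho|v|^2=-\int\rho^2\dv v$. The integration by parts is justified because $\rho$ is bounded with finite second moment and $v$ grows at most linearly. Therefore, for a.e.\ $t$,
\begin{align*}
\frac d{dt}H_N&\le-\|\dot{\mathbf x}_N\|^2+\langle\dot{\mathbf x}_N,\mathbf v\rangle-\|\mathbf v\|^2+\int\dv v\,(2\rho\,d\mu_N-\rho^2dx)+2d\Lambda\int\phi_-\,d\mu_N\\
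&=-\|\dot{\mathbf x}_N-\mathbf v\|^2+d\Lambda H_N+\delta_N,
\end{align*}
where, for the monotone field $\psi=v+\Lambda\,\mathrm{id}$,
\[
\delta_N=\int\dv\psi\,(2\rho\,d\mu_N-\rho^2dx)-E_N[\psi].
\]
In the second line we used $\langle\dot{\mathbf x}_N,\mathbf v\rangle=E_N[v]=E_N[\psi]-d\Lambda F_N$.

\step{Step 2: Gronwall's lemma.} For a.e.\ $t$, $\rho(t)$ is integrable and semiconvex, hence vanishes at infinity. As $F_N(t)\le F_N(0)$, Lemma~\ref{lem:weight} gives $(\delta_N(t))_+\to0$. Since $E_N[\psi]\ge0$, we have $\delta_N\le4d\Lambda\|\rho\|_\infty$, so $\int_0^T(\delta_N)_+\to0$ by dominated convergence. Lemma~\ref{lem:weight} with $\psi=\mathrm{id}$, together with $\phi\le\rho$, gives $\liminf H_N(T)\ge0$; here we increase $T$ slightly if needed so that $\Lambda(T)<\infty$. Gronwall's lemma now yields
\[
\limsup_N\int_0^T\|\dot{\mathbf x}_N-\mathbf v\|^2dt\le C\lim_NH_N(0)=C\Big(E-2\int\phi(0)\,d\nu+\int\rho_0^2\Big).
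\]

\step{Step 3: Comparison of trajectories.} The field $v(t)$ is $\Lambda(t)$-Lipschitz, and $|v(t,0)|\le C(1+\Lambda(t))$ by interpolation. So its flow $\Phi_t$ is well defined and $C$-Lipschitz. Since $\partial_t\rho+\dv(\rho v)=0$, we have $\rho(t)=(\Phi_t)_\#\rho_0$. By Gronwall's lemma again, $\|\x(t)-(\Phi_t(x_i(0)))_i\|\le C\int_0^T\|\dot{\mathbf x}_N-\mathbf v\|\,dt$. Finally $W_2((\Phi_t)_\#\mu_N(0),\rho(t))\le CW_2(\mu_N(0),\rho_0)$, and the triangle inequality concludes.
\end{proof}

\subsection{Examples of regular solutions}\label{sec:regular}
\begin{lem}\label{lem:dense}
Let $w=(1+|x|^2)^{-k/2}$ with $k>d+2$. Let $\rho_0$ be a probability density such that $\rho_0/w$ is uniformly H\"older continuous and lies between two positive constants. Then $\rho$ is regular on $[0,\infty)$.
\end{lem}
\begin{proof}
Fix $T$. Let $aw\le\rho_0\le Aw$ with $a\le1$, and choose $C_0$ with $|\Delta w^2|\le C_0w$. On $[0,T]$, $ae^{-C_0t}w$ is a subsolution, and $Ae^tw(x/R)$ is a supersolution if $R^2\ge\max(1,C_0Ae^T)$. By comparison, $\rho/w$ lies between two positive constants on $[0,T]\times\R^d$.

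Fix $x_0$ and let $\lambda=w(x_0)\le1$. The function $\tilde\rho(t,z)=\lambda^{-1}\rho(t,x_0+\sqrt\lambda z)$ solves the same equation. On $[0,T]\times B_2$ it is bounded above and below, and its initial datum is H\"older continuous, uniformly in $x_0$. The equation is thus uniformly parabolic there, and $\tilde\rho$ is uniformly $\gamma$-H\"older on $[0,T]\times B_1$ in the parabolic metric, for some $\gamma>0$ \cite[Ch.~III, \S10]{LSU}. Interior Schauder estimates for $\tilde\rho-\tilde\rho(t,0)$ on a cylinder of radius $c\sqrt t$ give $|D^2\rho(t,x_0)|=|D^2\tilde\rho(t,0)|\le Ct^{\gamma/2-1}$. So \eqref{reg} holds with $\phi=\rho$.
\end{proof}

\begin{remark}
Barenblatt solutions started at a positive time are regular on $[0,\infty)$, with $\phi$ the quadratic polynomial defining them. More generally, suppose that on $[0,T_*]$ a compactly supported solution is smooth up to a smooth free boundary, on which $\nabla\rho\ne0$. Extend it to a smooth $\phi$, negative outside the support and constant far away. Then $\partial_t\phi-2|\nabla\phi|^2$ vanishes on the free boundary, so it is $O(|\phi|)$, and \eqref{reg} holds with a large constant $\Lambda$.
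\end{remark}

\subsection{Conclusion: proof of Theorem~\ref{th2}}
By Lemma~\ref{lem:energy} it suffices to prove (C1). For (i), apply Proposition~\ref{prop:stab} with $\nu=\rho_0$ and $E=\int\rho_0^2$. The right-hand side vanishes, because $\phi(0)\rho_0=\rho_0^2$.

For (ii), let $S_T(\rho_0)$ be the supremum of $\limsup_N\sup_{t\le T}W_2(\mu_N(t),\rho(t))$ over all sequences of data satisfying (H1)--(H2). Let $\bar\rho_0$ be as in Lemma~\ref{lem:dense}; such densities are dense in $\mathcal X$. Apply Proposition~\ref{prop:stab} to the solution with datum $\bar\rho_0$, with $\nu=\rho_0$ and $E=\int\rho_0^2$, and use the contraction property. We get
\[
S_T(\rho_0)\le C(\bar\rho_0,T)\big(W_2(\rho_0,\bar\rho_0)+\|\rho_0-\bar\rho_0\|_{L^2}\big)\qquad\text{for all }\rho_0\in\mathcal X.
\]
So the interior of $\{S_n<1/n\}$ is dense in $\mathcal X$ for each integer $n\ge1$. By Baire's theorem the intersection $\mathcal G$ of these interiors is a dense $G_\delta$, and $S_T=0$ on $\mathcal G$ for all $T$.\qed

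\section{Non-convergence above the critical exponent}\label{sec:super}
Let $s>d\ge2$. The idea is to start from an arrangement that is locally a copy of $\mathcal C$ and has a rotational symmetry of order about $N^{1/d}$. The flow preserves this symmetry, which keeps each particle close to its rotated copy. The solution of \eqref{pme} has regions of arbitrarily low density, where this is incompatible with minimal energy.

\begin{lem}\label{lem:inf}
The infimum of $e$ over periodic configurations is $C_{s,d}$.
\end{lem}
\begin{proof}
Using the points of $\mathcal C$ in a large cube as competitors in \eqref{Csd} gives $C_{s,d}\le e(\mathcal C)$. Conversely, repeat an $n$-point minimizer in $[0,1]^d$ with period $1+\eta$ in each direction. The interaction of one cell with all the others is $O_\eta(n^2)=o(n^{1+s/d})$. After rescaling to density one, the energy tends to $(1+\eta)^sC_{s,d}$ as $n\to\infty$.
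\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
\emph{Step 1: The initial data.} After a rotation, $\mathcal C$ is invariant under translation by $(\ell,0,\dots,0)$ for some $\ell>0$. Write its points as $(a,w)\in\R\times\R^{d-1}$. For a large integer $n$, cut $[1,2]^{d-1}$ into $\lfloor\sqrt n\rfloor^{d-1}$ equal cubes $K$. Let $r_K$ be the first coordinate of the center of $K$, and set
\[
\lambda_K=\frac{2\pi r_K}{n\ell},\qquad\Omega_K=\{(r,x_3,\dots,x_d)\in K\}.
\]
For each $(a,w)\in\mathcal C$ with $0\le a<n\ell$, $\lambda_Kw\in K$ and $\operatorname{dist}(\lambda_Kw,\partial K)\ge1/n$, place a particle at
\[
\text{polar angle }\frac{2\pi a}{n\ell}\text{ in the }(x_1,x_2)\text{-plane},\qquad(r,x_3,\dots,x_d)=\lambda_Kw.
\]
The differential of this map is $\lambda_K$ times an isometry, up to a relative error $O(n^{-1/2})$. The particles are at mutual distances at least $c/n$. Their number in $\Omega_K$ is $N_K=(1+o(1))\lambda_K^{-d}|\Omega_K|$, uniformly in $K$. Thus the total number $N$ is comparable to $n^d$, and $\lambda_K^{-d}=(1+o(1))N\rho_*$ on $\Omega_K$. The same count applies to any fixed angular sector of $\Omega_K$, so (H1) holds. We pass to a sequence of $n$ along which $N$ increases.

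\step{Step 2: Their energy.} Fix $A>1$. By the separation and $s>d$, each sum $\sum_{j\ne i}|x_i-x_j|^{-s}$ is at most $Cn^s$, and the terms with $|x_i-x_j|>A/n$ contribute at most $CA^{d-s}n^s$ to it. Only $o(N)$ particles lie within $2A/n$ of the boundary of their $\Omega_K$. Around any other particle, up to distance $A/n$, the distances are those of $\lambda_K\mathcal C$ multiplied by $1+o(1)$. The points of a period cell of $\mathcal C$ occur with asymptotically equal frequencies. Letting $n\to\infty$ and then $A\to\infty$,
\[
\sum_{i\ne j}|x_i-x_j|^{-s}=(1+o(1))\,e(\mathcal C)\sum_KN_K\lambda_K^{-s}=(1+o(1))\,e(\mathcal C)N^{1+s/d}\F(\rho_*).
\]
This is the stated limit of $F_N(0)$.

\step{Step 3: The symmetry persists.} The rotation by $2\pi/n$ in the $(x_1,x_2)$-plane permutes the initial particles, and fixes none of them. By uniqueness for \eqref{ode}, it acts by the same permutation at all times. So every particle $x_i(t)$ has another one within distance $2\pi|x_i(t)|/n$. Write
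\[
F_N=\frac1N\sum_i\mathsf e_i,\qquad\mathsf e_i=\frac1{C_{s,d}N^{s/d}}\sum_{j\ne i}|x_i-x_j|^{-s}.
\]
Since $n^d$ is comparable to $N$, there is $c_0>0$ such that
\begin{equation}\label{hoop}
\mathsf e_i(t)\ge c_0|x_i(t)|^{-s}\qquad\text{for all }i,\ t\text{ and }N.
\end{equation}

\step{Step 4: Excess energy.} We claim that if $t>0$ and $\mu_N(t)\rightharpoonup\rho(t)$ along a subsequence, then along it
\begin{equation}\label{excess}
\liminf_NF_N(t)>\F(\rho(t)).
\end{equation}
The density $\rho=\rho(t)$ is continuous, nonzero, and supported in a ball $B_R$. Put $\kappa=c_0R^{-s}$. There is a closed cube $K_0\subset B_R$ on which $0<\rho^{s/d}<\kappa$. By \eqref{hoop},
\[
\liminf_N\frac1N\sum_{x_i\in K_0}\mathsf e_i\ge\kappa\int_{K_0}\rho>\int_{K_0}\rho^{1+s/d}.
\]
Let $K_1,\dots,K_m$ be pairwise disjoint closed cubes, disjoint from $K_0$. Keeping only the pairs inside each of them, \eqref{Csd} and scaling give
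\[
\liminf_N\frac1N\sum_{x_i\notin K_0}\mathsf e_i\ge\sum_{j=1}^m|K_j|^{-s/d}\Big(\int_{K_j}\rho\Big)^{1+s/d}.
\]
By continuity of $\rho$, the right-hand side can be made arbitrarily close to $\int_{\R^d\setminus K_0}\rho^{1+s/d}$. Adding the two bounds proves \eqref{excess}.

\step{Step 5: Conclusion.} If (C1) held along a subsequence, Lemma~\ref{lem:energy} would contradict \eqref{excess} at $t=T/2$. This proves the first assertion.

Now let $\mathcal C$ minimize $e$. Then (H2) holds by Lemma~\ref{lem:inf}. Suppose that, along a subsequence, $\mu_N(t)\rightharpoonup\rho(t)$ for all $t\in[0,T]$. For any partition $(t_j)$ of $[0,T]$, \eqref{ident} gives
\[
F_N(0)-F_N(T)\ge\sum_j\frac{W_2(\mu_N(t_j),\mu_N(t_{j+1}))^2}{t_{j+1}-t_j}.
\]
Use the narrow lower semicontinuity of $W_2$, and then refine the partition:
\[
\liminf_N\big(F_N(0)-F_N(T)\big)\ge\int_0^T|\dot\rho|^2dt=\F(\rho_*)-\F(\rho(T)).
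\]
With (H2) this gives $\limsup F_N(T)\le\F(\rho(T))$, which contradicts \eqref{excess}.
\end{proof}

\begin{remark}
Changing the constant in \eqref{pme} does not restore (C1) for these well-prepared data. Suppose $\mu_N(t)\to\rho(\gamma t)$ in $W_2$ on $[0,T]$, for some $\gamma>0$. The proof of Lemma~\ref{lem:energy} gives $F_N(t)\to\gamma\F(\rho(\gamma t))$ on $(0,T)$. The argument of Step~4 then forces $\gamma>1$, whereas $F_N(t)\le F_N(0)$ forces $\gamma\le1$ as $t\to0$.
\end{remark}

\begin{thebibliography}{CKMRV}
\bibitem[AGS]{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, Birkh\"auser, 2005.
\bibitem[AB]{AB} D. G. Aronson, P. B\'enilan, R\'egularit\'e des solutions de l'\'equation des milieux poreux dans $\R^N$, \emph{C. R. Acad. Sci. Paris} 288 (1979).
\bibitem[At]{At} H. Attouch, \emph{Variational convergence for functions and operators}, Pitman, 1984.
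\bibitem[CEFS]{CEFS} J. A. Carrillo, C. Elbar, S. Fronzoni, J. Skrzeczkowski, Rate of convergence for a nonlocal-to-local limit in one dimension, arXiv:2505.07015.
\bibitem[CGS]{CGS} J. A. Carrillo, P. Gwiazda, J. Skrzeczkowski, A new formula for the Wasserstein distance between solutions to (nonlinear) continuity equations, arXiv:2603.25634.
\bibitem[CKMRV]{CKMRV} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko, M. Viazovska, Universal optimality of the $E_8$ and Leech lattices and interpolation formulas, \emph{Ann. of Math.} 196 (2022).
\bibitem[DM]{DM} M. Di Francesco, D. Matthes, The Aronson--B\'enilan estimate for a Lagrangian particle discretization of the porous medium equation, arXiv:2602.06835.
\bibitem[Du]{Du} M. Duerinckx, Mean-field limits for some Riesz interaction gradient flows, \emph{SIAM J. Math. Anal.} 48 (2016).
\bibitem[GMN]{GMN} T. Gallou\"et, Q. M\'erigot, A. Natale, Convergence of a Lagrangian discretization for barotropic fluids and porous media flow, arXiv:2105.12605.
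\bibitem[GMPS]{GMPS} A. Garroni, P. van Meurs, M. A. Peletier, L. Scardia, Convergence and non-convergence of many-particle evolutions with multiple signs, arXiv:1810.04934.
\bibitem[HS]{HS} D. P. Hardin, E. B. Saff, Minimal Riesz energy point configurations for rectifiable $d$-dimensional manifolds, \emph{Adv. Math.} 193 (2005).
\bibitem[KP]{KP} I. Kim, S. Park, Convergence of particle systems to the porous medium equation in the full moderate interaction regime, arXiv:2612.15945.
\bibitem[LSU]{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, AMS, 1968.
\bibitem[Li]{Li} P.-L. Lions, \emph{Mathematical topics in fluid mechanics, Vol.~1}, Oxford University Press, 1996.
\bibitem[MS]{MS} C. McSwiggen, S. Serfaty, Hydrodynamics for hypersingular interactions by $\Gamma$-convergence of gradient flows, arXiv:2610.34136.
\bibitem[Oe]{Oe} K. Oelschl\"ager, Large systems of interacting particles and the porous medium equation, \emph{J. Differential Equations} 88 (1990).
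\bibitem[OA]{OA} OpenAI, Universal optimality of the triangular lattice, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem[RP]{RP} F. Rothen, P. Piera\'nski, Mechanical equilibrium of conformal crystals, \emph{Phys. Rev. E} 53 (1996).
\bibitem[SS]{SS} E. Sandier, S. Serfaty, Gamma-convergence of gradient flows with applications to Ginzburg--Landau, \emph{Comm. Pure Appl. Math.} 57 (2004).
\bibitem[Se]{Se} S. Serfaty, Mean field limit for Coulomb-type flows (appendix with M. Duerinckx), \emph{Duke Math. J.} 169 (2020).
\bibitem[St]{St} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.
\bibitem[Va]{Va} J. L. V\'azquez, \emph{The porous medium equation: mathematical theory}, Oxford University Press, 2007.
\end{thebibliography}
\end{document}
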